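\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[a4paper,left=25mm,top=31mm,right=25mm,bottom=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Berry's cancellation for non-Gaussian random eigenfunctions}
\author{Claude}
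\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the variance and the limit law of the nodal length of random spherical harmonics and of arithmetic random waves with i.i.d.\ coefficients having finite moments. The coefficients may be discrete. Berry's cancellation persists for every such law, which settles two conjectures of Kabluchko, Sartori and Wigman in the negative. On the sphere the variance is $\frac1{32}\log\ell+O(1)$ and the fluctuations are normal, whatever the law, but the mean is displaced by a multiple of the fourth cumulant times $\log\ell$. On the torus the Gaussian variance is multiplied by $(\E|a|^4-1)^2$, so that a second cancellation occurs for coefficients of constant modulus.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a Laplace eigenfunction on a compact surface, and let $\cV(f)$ be the length of its nodal set $f^{-1}(0)$. Berry \cite{Berry} discovered that, for Gaussian monochromatic waves, the natural leading term in the variance of the nodal length vanishes. This \emph{Berry cancellation} is best understood for the following two ensembles.

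The \emph{random spherical harmonics} of degree $\ell$ are the functions
\begin{equation}\label{eq:sphere}
f_\ell=\sqrt{\frac{4\pi}{2\ell+1}}\sum_{m=-\ell}^{\ell}a_mY_{\ell,m}
\end{equation}
on the unit sphere $\Sph$, with real i.i.d.\ coefficients $a_m$. Here $\{Y_{\ell,m}\}$ is the standard real orthonormal basis. In terms of the usual complex harmonics $Y_\ell^m$, it consists of $Y_\ell^0$ and of $\sqrt2\operatorname{Re}Y_\ell^m$, $\sqrt2\operatorname{Im}Y_\ell^m$ for $1\le m\le\ell$. For standard Gaussian $a_m$, Wigman \cite{Wig} proved that
\begin{equation}\label{eq:Wigman}
\Var\cV(f_\ell)=\frac1{32}\log\ell+O(1),
\end{equation}
whereas the natural order would be $\ell$. Marinucci, Rossi and Wigman \cite{MRW} proved that in this case the standardised nodal length converges in law to a standard Gaussian.

The \emph{arithmetic random waves} are the functions
\begin{equation}\label{eq:torus}
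g_n(x)=\frac1{\sqrt{\cN_n}}\sum_{\mu\in\Lambda_n}a_\mu e^{2\pi i\langle\mu,x\rangle},\qquad
\Lambda_n=\{\mu\in\Z^2:|\mu|^2=n\},\quad \cN_n=|\Lambda_n|,
\end{equation}
on $\R^2/\Z^2$. We fix a set $\Lambda_n^+$ containing one point of each pair $\pm\mu$. The $a_\mu$, $\mu\in\Lambda_n^+$, are complex and i.i.d., and $a_{-\mu}=\overline{a_\mu}$. For Gaussian $a_\mu$, Krishnapur, Kurlberg and Wigman \cite{KKW} found the asymptotics of the variance, whose order is $n/\cN_n^2$ rather than $n/\cN_n$. The limit laws were found in \cite{MPRW}.

Kabluchko, Sartori and Wigman \cite{KSW} showed that, for a wide class of band-limited functions, the leading term of the \emph{expected} nodal volume does not depend on the law of the coefficients. They conjectured that the variance behaves differently: for non-Gaussian coefficients the terms of order $\ell$ and $n/\cN_n$ should in general reappear (see section~\ref{sec:conj}). We show that they do not, and we identify the way in which the law does enter.

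\begin{thm}\label{thm:sphere}
Let $a$ be a real random variable with $\E a=0$, $\E a^2=1$ and finite moments of all orders, and put $\kappa=\E a^4-3$. Let the $a_m$ in \eqref{eq:sphere} be independent copies of $a$. Then, as $\ell\to\infty$,
\begin{align}
\E\,\cV(f_\ell)&=\sqrt2\,\pi\ell-\frac{\kappa}{32\sqrt2}\log\ell+O(1),\label{eq:meanS}\\
\Var\cV(f_\ell)&=\frac1{32}\log\ell+O(1),\label{eq:varS}
\end{align}
and $(\cV(f_\ell)-\E\,\cV(f_\ell))/\sqrt{\Var\cV(f_\ell)}$ converges in law to a standard Gaussian.
\end{thm}

For the torus, let $\theta_\mu$ be the argument of $\mu$, and put $\beta_n=\cN_n^{-1}\sum_{\mu\in\Lambda_n}\cos4\theta_\mu$.

\begin{thm}\label{thm:torus}
Let $a$ be a complex random variable with $\E a=\E a^2=0$, $\E|a|^2=1$ and finite moments of all orders, and put $\tau=\E|a|^4-1$. Let the $a_\mu$, $\mu\in\Lambda_n^+$, in \eqref{eq:torus} be independent copies of $a$. There is $c>0$ such that, as $\cN_n\to\infty$,
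\begin{align}
\E\,\cV(g_n)&=\pi\sqrt{\frac n2}\left(1+\frac{1-\tau}{16\,\cN_n}+O(\cN_n^{-1-c})\right),\label{eq:meanT}\\
\Var\cV(g_n)&=\frac{\pi^2}{128}\,\frac{n}{\cN_n^2}\left(\tau^2(1+\beta_n^2)+O(\cN_n^{-c})\right).\label{eq:varT}
\end{align}
If in addition $\beta_n\to\beta$, then, with $X_1,X_2$ independent standard Gaussians,
\begin{equation}\label{eq:lawT}
\frac{\cN_n}{\sqrt n}\bigl(\cV(g_n)-\E\,\cV(g_n)\bigr)\overset{d}{\longrightarrow}
\frac{\pi\tau}{16\sqrt2}\bigl(2-(1+\beta)X_1^2-(1-\beta)X_2^2\bigr).
\end{equation}
\end{thm}

Neither theorem requires the law of $a$ to be continuous or symmetric, and Theorem~\ref{thm:torus} places no arithmetic condition on $n$ other than $\cN_n\to\infty$. The assumption $\E a^2=0$ says that $g_n$ has the same covariance as the Gaussian arithmetic random wave.

\subsection*{Some conventions}
The notation $A\lesssim B$ or $A=O(B)$ means $|A|\le CB$, and $A\asymp B$ means $A\lesssim B\lesssim A$. The constants $C,c>0$ may depend on the law of $a$, and may differ between occurrences. For a random variable, $\|\cdot\|_p$ is the $L^p(\PP)$ norm. We put $\cV(0)=0$. The Fourier transform is $\hat g(t)=\int e^{-i\langle t,z\rangle}g(z)\,dz$. In every dimension, $\omega$ is a fixed smooth radial function with values in $[0,1]$, equal to $1$ for $|z|\le1$ and to $0$ for $|z|\ge2$. Points of $\R^3$ are written $z=(z_0,z')\in\R\times\R^2$. Throughout, $\ell$ and $\cN_n$ are large.

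\section{Discussion}

\subsection{Earlier non-Gaussian results}
For nodal sets on surfaces, the non-Gaussian literature has mostly concerned first order asymptotics and local limits. Besides \cite{KSW}, which contains the leading term of \eqref{eq:meanS} for Bernoulli coefficients, we mention the work of Angst, Pham and Poly \cite{APP} on bivariate trigonometric polynomials, of Chang, Nguyen, Nguyen and Vu \cite{CNNV} on nodal intersections, and of Sartori \cite{Sar} on nodal domains.

More is known in dimension one. Bally, Caramellino and Poly \cite{BCP} proved that the leading constant in the variance of the number of zeros of a random trigonometric polynomial depends on the fourth moment. Do, Nguyen and Nguyen \cite{DNN} extended this to discrete laws, and Aguirre and Nguyen \cite{AN} obtained a central limit theorem for Weyl polynomials. In these problems the variance has its natural order. The proofs of Berry's cancellation known to us, including the recent one of Stecconi and Todino \cite{ST} on more general manifolds, concern Gaussian fields or their normalisations.

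\subsection{The conjectured variance asymptotics}\label{sec:conj}
Motivated by \cite{BCP}, the authors of \cite[\S2.2]{KSW} proposed that
\[
\Var\cV(f_\ell)=c_1\ell+c_2\log\ell+O(1),\qquad
\Var\cV(g_n)\sim\tilde c_1\frac n{\cN_n}+\tilde c_2\frac n{\cN_n^2},
\]
with all four constants depending on the law, and with $c_1,\tilde c_1$ vanishing only for special laws. They allowed that $c_1$ and $\tilde c_1$ might vanish identically, as the less likely alternative. By our theorems,
\[
c_1=\tilde c_1=0,\qquad c_2=\frac1{32},\qquad \tilde c_2=\frac{\pi^2}{128}\,\tau^2(1+\beta_n^2).
\]
The conjectures were phrased for laws of unit variance. Like \cite{BCP}, we assume that all moments are finite, and we do not address heavy tails.

The qualitative difference from the Gaussian case anticipated in \cite{KSW} appears elsewhere. On the sphere, the second term of \eqref{eq:meanS} is much larger than the standard deviation when $\kappa\neq0$. So the nodal length of a single sample distinguishes Bernoulli from Gaussian coefficients with probability tending to one. On the torus, $\tau=0$ exactly when $|a|=1$, for instance when $a$ is uniform on $\{\pm1,\pm i\}$ or on the unit circle. The variance is then smaller than the Gaussian one by a power of $\cN_n$.

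\subsection{On the proofs}
Formally, the nodal length is $\int\delta(f)|\nabla f|$. In the Hermite expansion of the integrand, the quadratic term integrates to zero by Green's formula. This explanation of the cancellation, and the role of the quartic term, come from \cite{MPRW,MRW}. For discrete coefficients the expansion has no meaning as it stands. If $f(x)$ is a sum of about $N$ comparable terms, its characteristic function can return to $1$ at frequencies of size $\sqrt N$, while we need two-point correlations with an average error $O(N^{-2})$ or better. In \cite{DNN} such resonances are avoided by a Diophantine condition which discards a proportion of about $1/N$ of all pairs of points. We cannot afford that loss.

We count the resonances instead. After integration in $x$, the part of $\delta(f)|\nabla f|$ with frequency about $T$ in the variable $f$ lives where $|\nabla f|\lesssim T^{-1/2}$, and there its Fourier transform has mass $T^{1/2}$. Varying the frequency and the point $x$ gives three parameters. A sumset argument, in the spirit of Hal\'asz \cite{Hal}, shows that resonances occupy a proportion $O(N^{-3/2})$ of this parameter space. It suffices to go up to $T\approx N^{3/4}$, so the relative error is about $N^{-9/8}$, which is below the size $N^{-1}$ of the fluctuations. This is carried out in section~\ref{sec:smooth}. In section~\ref{sec:expand} the remaining low frequencies are treated by an Edgeworth expansion (cf.\ \cite{BR,BCP,DNN}), in which the correlation between two points is regarded as one more small cumulant. Sections~\ref{sec:proofS} and~\ref{sec:proofT} analyse the quartic term.

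\section{Preliminaries}

\subsection{A common setting}
On the sphere put $\cN=2\ell+1$ and $R=\sqrt{\ell(\ell+1)/2}$. On the torus put $\cN=\cN_n$ and $R=\pi\sqrt{2n}$. Let $M$ be the surface dilated by the factor $R$, and let $f$ be our random function viewed on $M$. Then $\Delta f+2f=0$, and the nodal length $\cL$ of $f$ is $R$ times the original one. We set
\[
\Theta=|M|/\cN,
\]
where $|M|$ is the area. On the sphere, $\Theta\asymp R\asymp\ell$.

We write $f=\sum_i\langle\xi_i,u_i\rangle$, where the $\xi_i\in\R^d$ are i.i.d., centred, and have identity covariance. On the sphere $d=1$ and $\xi_m=a_m$. On the torus $d=2$, the index is $\mu\in\Lambda_n^+$, and
\[
\xi_\mu=\sqrt2\,(\operatorname{Re}a_\mu,\operatorname{Im}a_\mu),\qquad
u_\mu(x)=\sqrt{2/\cN}\,(\cos,-\sin)\bigl(2\pi\langle\mu,x\rangle/R\bigr).
\]
In a local orthonormal frame,
\[
Z(x):=(f(x),\nabla f(x))=\sum_iv_i(x)\xi_i,\qquad \sum_iv_i(x)v_i(x)^{\mathsf T}=I_3,
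\]
with $3\times d$ matrices $v_i$. The second identity follows from the addition theorem on the sphere, and from the invariance of $\Lambda_n$ under rotation by $\pi/2$ on the torus. All the functions of $Z(x)$ that we integrate over $M$ are radial in $\nabla f$, so the choice of frame is immaterial.

On the sphere let $D(x)=1+R\sin\theta$, where $\theta$ is the colatitude of $x$. The area of $\{D\le t\}$ is $O(t^2)$. The effective number of terms in $f(x)$ is
\[
N(x)=D(x)/\log\ell\quad\text{on the sphere},\qquad N(x)=\cN\quad\text{on the torus}.
\]

\begin{lem}\label{lem:flat}
For each fixed $k\ge0$ we have $\sum_i|\nabla^ku_i(x)|^2\lesssim1$ and $\sum_i|\nabla^ku_i(x)|^4\lesssim1/N(x)$. On the sphere, with $b_m=\sqrt{4\pi/\cN}\,|Y_\ell^m|$, we also have
\begin{equation}\label{eq:envelope}
|\nabla^ku_m|\lesssim\sum_{|j|\le k}b_{m+j},\qquad \sum_mb_m^4\lesssim\frac1{N(x)},\qquad\sum_mb_m^6\lesssim D(x)^{-3/2}.
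\end{equation}
\end{lem}

\begin{proof}
The toral case is immediate. On the sphere, the three infinitesimal rotations, divided by $R$, form a tight frame in each tangent plane of $M$ and have bounded derivatives. They map $Y_\ell^m$ to combinations of $Y_\ell^{m-1},Y_\ell^m,Y_\ell^{m+1}$ with bounded coefficients. This gives the first bound in \eqref{eq:envelope}. By the addition theorem,
\[
\sum_mb_m^2e^{im\alpha}=P_\ell(\cos\vartheta),\qquad \sin(\vartheta/2)=\sin\theta\,|\sin(\alpha/2)|,
\]
where $P_\ell$ is the Legendre polynomial. In particular $\sum b_m^2=1$. We have $|P_\ell(\cos\vartheta)|\lesssim(1+\ell\sin\vartheta)^{-1/2}$ and $\sin\vartheta\ge\sin\theta|\sin\alpha|$, so this function of $\alpha$ is $O((1+D|\sin\alpha|)^{-1/2})$. Parseval's identity gives $\sum b_m^4\lesssim D^{-1}\log\ell$. The Hausdorff--Young inequality from $L^{3/2}$ to $\ell^3$ gives $\sum b_m^6\lesssim D^{-3/2}$.
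\end{proof}

By Lemma~\ref{lem:flat} and the inequalities of Marcinkiewicz--Zygmund and Sobolev,
\begin{equation}\label{eq:moments}
\Bigl\|\sup_{B(x,1)}|\nabla^kf|\Bigr\|_p\lesssim_{k,p}1\qquad(x\in M,\ k\ge0,\ p<\infty).
\end{equation}
Let $r(x,y)\le1$ be the operator norm of $\E[Z(x)Z(y)^{\mathsf T}]=\sum_iv_i(x)v_i(y)^{\mathsf T}$. By Lemma~\ref{lem:flat} it is uniformly Lipschitz.

\begin{lem}\label{lem:r}
On the sphere, $r(x,y)\lesssim(1+\ell\sin\vartheta)^{-1/2}$, where $\vartheta$ is the angle between $x$ and $y$, and $\iint_{M^2}r^5\lesssim\Theta^2$. On the torus, $\iint_{M^2}r^6\lesssim\Theta^2\cN^{-1/2}$.
\end{lem}

\begin{proof}
On the sphere, use frames adapted to the geodesic from $x$ to $y$. Up to sign, the non-zero entries of the matrix are $R^{-j}\partial_\vartheta^jP_\ell(\cos\vartheta)$ for $j=0,1,2$, and $R^{-2}P_\ell'(\cos\vartheta)$. The pointwise bound follows from the classical estimates for $P_\ell$ and $P_\ell'$ \cite[Theorem 7.32.2]{Sze} and Legendre's equation. Integrating it gives the second bound.

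On the torus each entry has the form $\cN^{-1}\sum_\mu c_\mu e^{2\pi i\langle\mu,x-y\rangle/R}$ with $|c_\mu|\le2$. By a theorem of Bombieri and Bourgain \cite{BB}, the equation $\mu_1+\dots+\mu_6=0$ has $O(\cN^{7/2})$ solutions in $\Lambda_n$, and the claim follows. (We do not need the recent improvement \cite{XZ}.)
\end{proof}

\subsection{Cells and zones}
We partition $M$ into Borel \emph{cells} of area $\asymp1$ and of diameter at most a small constant $c_0$. A pair of cells is \emph{regular} if $r\le1/2$ on their product, and \emph{singular} otherwise. On the product of a singular pair we have $r\ge1/4$. By Lemma~\ref{lem:r},
\begin{equation}\label{eq:singular}
\text{the number of singular pairs is }O(\Theta^2).
\end{equation}

We also use $O(\log\cN)$ \emph{zones} $U\subset M$, each with a number $N$ and a cut-off $\chi_U$. On the torus there is one zone, $U=M$, with $N=\cN$ and $\chi_U=1$. On the sphere, for each $j$ with $2^j\ge\ell^{1/4}$ we take
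\[
U=\{2^{j-2}\le D\le2^{j+2}\},\qquad N=2^j/\log\ell,\qquad \chi_U=\omega(D/2^j)-\omega(D/2^{j-1}),
\]
omitting those $j$ for which $\chi_U\equiv0$. In both cases $\chi_U$ has bounded derivatives of each order, $U$ contains the $1$-neighbourhood of $\supp\chi_U$, and $N(x)\asymp N$ within bounded distance of $U$. Moreover,
\begin{equation}\label{eq:zone}
\cN^{1/5}\le N\le\cN,\qquad\text{and $U$ meets }O(\Theta N\log\cN)\text{ cells}.
\end{equation}
Put $\chi=\sum_U\chi_U$. On the sphere, $1-\chi$ is supported in two polar caps of radius $\asymp\ell^{1/4}$, whose boundaries lie in a zone.

\subsection{Characteristic functions}
For $w=(w_i)$ with $w_i\in\R^d$, let $\varphi(w)=\prod_i\E e^{i\langle\xi_i,w_i\rangle}$ and $|w|_p=(\sum_i|w_i|^p)^{1/p}$. With $\xi_i'$ an independent copy of $\xi_i$, define
\[
|w|_*^2=\sum_i\Bigl(1-\bigl|\E e^{i\langle\xi_i,w_i\rangle}\bigr|^2\Bigr)=\frac12\sum_i\E\bigl|1-e^{i\langle\xi_i-\xi_i',w_i\rangle}\bigr|^2.
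\]
The inequalities $1-x\le e^{-x}$ and $1-\cos x\ge x^2/2-x^4/24$, and the triangle inequality in $L^2$, give
\begin{equation}\label{eq:star}
|\varphi(w)|\le e^{-|w|_*^2/2},\qquad |w|_*^2\ge|w|_2^2-C|w|_4^4,\qquad |w-w'|_*\le|w|_*+|w'|_*.
\end{equation}

\begin{lem}\label{lem:char}
Let $N\ge1$ and $N(x),N(y)\gtrsim N$. Let $X=Z(x)$, or let $X=(Z(x),Z(y))$ with $r(x,y)\le1/2$.
\begin{enumerate}
\item The characteristic function of $X$ satisfies $|\partial^\alpha\varphi_X(t)|\lesssim_\alpha e^{-c|t|^2}$ for $|t|\le c\sqrt N$.
\item The probability that $k$ given coordinates of $X$ lie in given intervals of lengths $\delta_1,\dots,\delta_k$ is $O\bigl(\prod_j(\delta_j+N^{-1/2})\bigr)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $X=\sum V_i\xi_i$, so that $\varphi_X(t)=\varphi(w)$ with $w_i=V_i^{\mathsf T}t$. Here $|w|_2^2\ge|t|^2/2$ and $|w|_4^4\lesssim|t|^4/N$. So \eqref{eq:star} gives (1) for $\alpha=0$. The same bound holds, up to a constant, when boundedly many factors are omitted from the product. Each derivative of positive order of the $i$-th factor is $O(|V_i|^2(1+|t|))$, and $\sum|V_i|^2\lesssim1$. Hence (1) follows from the Leibniz rule.

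Fix a Schwartz function $\psi\ge0$ with $\psi\ge1$ on $[-1,1]$ and $\supp\hat\psi\subset[-1,1]$. By Fourier inversion and (1), $\E\prod_{j\le k}\psi(c\sqrt N(X_j-z_j))\lesssim N^{-k/2}$ for all $z_j$. Covering the given intervals by intervals of length $N^{-1/2}$ proves (2).
\end{proof}

The next lemma is the only information that we need at frequencies beyond $\sqrt N$.

\begin{lem}\label{lem:Halasz}
Let $B\subset\R^6$ be a Borel set of diameter $O(T)$, where $T\gtrsim\sqrt N$. Suppose that a map $p\mapsto w(p)$ satisfies, for $p,p'\in B$,
\[
|w(p)-w(p')|_2\gtrsim|p-p'|,\qquad |w(p)-w(p')|_4\lesssim N^{-1/4}|p-p'|.
\]
Then $\int_B|\varphi(w(p))|\,dp\lesssim T^6N^{-3}$.
\end{lem}

\begin{proof}
Cut $B$ into $O(T^6N^{-3})$ pieces of diameter at most $c\sqrt N$. If $c$ is small and $p,p'$ lie in the same piece, then \eqref{eq:star} gives
\[
|p-p'|\lesssim|w(p)-w(p')|_*\le|w(p)|_*+|w(p')|_*.
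\]
So, within one piece, the set where $|w(p)|_*\le s$ has measure $O(s^6)$ for every $s>0$. The integral of $e^{-|w(p)|_*^2/2}$ over the piece is therefore $O(1)$.
\end{proof}

\subsection{Zeros on geodesics}
For a unit tangent vector $\zeta$ at $x$, let $F_\zeta(t)=f(\exp_x(t\zeta))$. This is an exponential sum with at most $\cN$ frequencies, all in $[-\sqrt2,\sqrt2]$. Its covariance is stationary, so $\E|F_\zeta(z)|^2\le e^{2\sqrt2|z|}$ for complex $z$. By Cauchy's estimates,
\begin{equation}\label{eq:complex}
\E\sup_{|z|\le2h}\bigl(|F_\zeta(z)|^2+|F_\zeta'(z)|^2\bigr)\le e^{Ch}\qquad(h\ge1).
\end{equation}
Let $\nu_h(\zeta)$ be the number of zeros of $F_\zeta$ in $[-h,h]$, with $\nu_h(\zeta)=0$ if $F_\zeta\equiv0$.

We use two results from Nazarov's paper \cite[Chapter 1]{Naz}. Langer's lemma states that a non-zero exponential sum with $k$ frequencies in an interval of length $\lambda$ has at most $k-1+\lambda s/2\pi$ zeros in an open interval of length $s$. Thus $\nu_h\lesssim\cN+h$. The Tur\'an--Nazarov inequality states that, for distinct integers $m_j$ and any set $E\subset\R/\Z$ of positive measure,
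\begin{equation}\label{eq:Turan}
\sum_{j=1}^k|c_j|\le\Bigl(\frac C{|E|}\Bigr)^{k-1}\sup_{\alpha\in E}\Bigl|\sum_{j=1}^kc_je^{2\pi im_j\alpha}\Bigr|.
\end{equation}

\begin{lem}\label{lem:zeros}
Let $\zeta$ be a random unit tangent vector independent of $f$. Suppose that its base point $x$ is uniformly distributed on the torus, or on a parallel of the sphere contained in a zone. Then $\|\nu_h(\zeta)\|_p\lesssim_p h+(\log\cN)^4$ for $1\le h\le\cN$ and $p<\infty$.
\end{lem}

\begin{proof}
Let $k=\lceil(\log\cN)^2\rceil$ and $\delta=\exp(-(\log\cN)^4)$. We may regard $x$ as uniformly distributed on a circle along which $k$ of the terms $\langle\xi_i,u_i\rangle$ are sinusoids with distinct positive integer frequencies and amplitudes at least $|\xi_i|/\cN$. On the torus, we condition on the closed geodesic through $x$ in the direction $(1,J)$, where the integer $J$ is so large that $\mu\mapsto\mu_1+J\mu_2$ is injective on $\Lambda_n$. On the sphere we use the parallel itself: since $\sum b_m^2=1$ and $\max b_m^2\lesssim N^{-1/2}$, at least $c\sqrt N\ge k$ indices $m\ge1$ have $b_m\ge1/\cN$.

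Let $\tilde f$ be obtained from $f$ by resampling these $k$ coefficients. Conditioning on $x$ and on the other coefficients, we get
\[
\PP(|f(x)|\le\delta)^2\le\PP(|f(x)|\le\delta,\ |\tilde f(x)|\le\delta)\le\PP(|f(x)-\tilde f(x)|\le2\delta).
\]
On the circle, $f-\tilde f$ has at most $2k$ Fourier coefficients. Outside an event of probability $e^{-ck}$, one of them has modulus at least $c/\cN$. By \eqref{eq:Turan}, the last probability is at most $e^{-ck}+C(C\cN\delta)^{1/(2k-1)}\lesssim e^{-c(\log\cN)^2}$.

Jensen's formula gives $\nu_h(\zeta)\lesssim\log(\sup_{|z|\le2h}|F_\zeta|/|f(x)|)$. By \eqref{eq:complex}, this is $O(h+(\log\cN)^4)$ outside an event of probability $O(e^{-c(\log\cN)^2})$. On that event we use $\nu_h\lesssim\cN$.
\end{proof}

\section{Smoothing the nodal length}\label{sec:smooth}

For $T>0$ let $\delta_T$ be the function on $\R$ with Fourier transform $\omega(\cdot/T)$. Put
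\[
T_0=\cN^{1/200},
\]
so that $T_0\le N^{1/40}$ in every zone. For a function $g$ on $\R^2$, let $g^\flat$ be the function with Fourier transform $\omega(\cdot/T_0)\hat g$. With $p(z')=|z'|$, define
\[
G(z)=\delta_{T_0}(z_0)\,p^\flat(z').
\]
In this section we show that $G(Z)$ may replace the Kac--Rice density $\delta(f)|\nabla f|$, with an error smaller than the fluctuations.

\begin{prop}\label{prop:smooth}
We have $\bigl\|\cL-\int_M\chi\,G(Z)\,dx\bigr\|_2\lesssim\Theta\cN^{-c}$.
\end{prop}

We work in one zone $U$ at a time, and put $\eps=1/100$ and $\eta_0=N^{-3/8}$. We first estimate a single dyadic block of frequencies, and then the part of the nodal set on which the gradient is small.

\subsection{A dyadic block}

\begin{lem}\label{lem:block}
Let $T_0\le T\le N$, $\eta\ge N^{-1/2}$ and $N^{-1}\le\mathfrak m\lesssim1$. Let $h$ belong to a fixed bounded subset of the Schwartz space, with $\hat h$ supported in $\{1\le|t|\le4\}$. Let $g$ be a smooth radial function supported in $\{|z'|\le2\eta\}$, such that
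\begin{equation}\label{eq:g}
\int|\hat g|\lesssim\mathfrak m,\qquad\int_{|t'|>N^{2/5}}|\hat g|\lesssim N^{-10}.
\end{equation}
Put $\Phi(z)=Th(Tz_0)g(z')$. Then, for every Borel function $\tilde\chi$ with $|\tilde\chi|\le1$,
\[
\Bigl\|\int_U\tilde\chi\,\Phi(Z)\,dx\Bigr\|_2\lesssim\Theta\log\cN\cdot\mathfrak mT\Bigl(N^{-1/2}+\eta\,(T^{-1/2}+N^{-1/4})\Bigr).
\]
\end{lem}

\begin{proof}
Expand the second moment as a sum over pairs of cells. Since $|g|\lesssim\mathfrak m$, Lemma~\ref{lem:char}(2) gives
\[
\E\,\Phi(Z(x))^2\lesssim\mathfrak m^2T^2\eta^2(T^{-1}+N^{-1/2}).
\]
By the Cauchy--Schwarz inequality and \eqref{eq:singular}, this accounts for the singular pairs. By \eqref{eq:zone}, it remains to prove that each regular pair $\mathcal C,\mathcal C'$ of cells meeting $U$ satisfies
\begin{equation}\label{eq:regular}
\int_{\mathcal C}\int_{\mathcal C'}\bigl|\E\,\Phi(Z(x))\Phi(Z(y))\bigr|\,dy\,dx\lesssim\mathfrak m^2T^2N^{-3}.
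\end{equation}

Choose $x_*\in\mathcal C$ and $y_*\in\mathcal C'$. On the discs of radius $c_0$ about these points, take normal coordinates and orthonormal frames with bounded derivatives, which agree at the centres. By Fourier inversion,
\begin{equation}\label{eq:inversion}
\E\,\Phi(Z(x))\Phi(Z(y))=\frac1{(2\pi)^6}\iint\hat\Phi(t)\hat\Phi(s)\varphi(w)\,dt\,ds,\qquad w_i=v_i(x)^{\mathsf T}t+v_i(y)^{\mathsf T}s,
\end{equation}
where $\hat\Phi(t)=\hat h(t_0/T)\hat g(t')$. By \eqref{eq:g} we may restrict the integral to $|t'|,|s'|\le N^{2/5}$. If $T\le c\sqrt N$ with $c$ small, then Lemma~\ref{lem:char}(1) gives $|\varphi(w)|\lesssim e^{-cT^2}\lesssim N^{-3}$ on the remaining domain, and \eqref{eq:regular} follows.

Suppose now that $T>c\sqrt N$. Fix $t'$ and $s'$, and regard
\[
w_i=t_0u_i(x)+t'\cdot\nabla u_i(x)+s_0u_i(y)+s'\cdot\nabla u_i(y)
\]
as a function of the six variables $(t_0,Tx,s_0,Ty)$. Split the range $T\le|t_0|,|s_0|\le4T$ into $O(1)$ squares of side at most $c_0T$, and let $(t_*,s_*)$ be a point of one of them. Together with the two discs, this square defines a convex set $B\subset\R^6$ of diameter $O(T)$. Write $u=(u_i)$. By Lemma~\ref{lem:flat}, the differential of $w$ on $B$ has norm $O(N^{-1/4})$ with respect to $|\cdot|_4$. With respect to $|\cdot|_2$, it differs by $O(c_0)+O(N^{-1/10})$ from the constant linear map with columns
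\[
u(x_*),\quad\frac{t_*}T\,\partial_1u(x_*),\quad\frac{t_*}T\,\partial_2u(x_*),\quad
u(y_*),\quad\frac{s_*}T\,\partial_1u(y_*),\quad\frac{s_*}T\,\partial_2u(y_*).
\]
Since $r(x_*,y_*)\le1/2$, the singular values of this map are at least $1/\sqrt2$. If $c_0$ is small enough, Lemma~\ref{lem:Halasz} therefore applies. Returning to the variables $x,y$ gives a factor $T^{-4}$, so
\[
\int_{\mathcal C}\int_{\mathcal C'}\iint_{T\le|t_0|,|s_0|\le4T}|\varphi(w)|\,dt_0\,ds_0\,dy\,dx\lesssim T^2N^{-3}.
\]
Integrating this against $|\hat g(t')\hat g(s')|$ proves \eqref{eq:regular}.
\end{proof}

\subsection{The nearly singular part of the nodal set}

\begin{lem}\label{lem:nearsing}
The length $X$ of the set $\Sigma=\{x\in\supp\chi_U:f(x)=0,\ |\nabla f(x)|\le2\eta_0\}$, taken to be $0$ if $f\equiv0$, satisfies $\|X\|_2\lesssim\Theta\cN^{-c}$.
\end{lem}

\begin{proof}
Put $\sigma=N^\eps\eta_0^2$ and $\eta=N^\eps\eta_0$, and let $A$ be the area of $\{x\in U:|f|\le\sigma,\ |\nabla f|\le\eta\}$. We claim that
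\begin{equation}\label{eq:area}
\|A\|_2\lesssim\Theta N^{-1/2+3\eps}\log\cN.
\end{equation}
With $\psi$ as in the proof of Lemma~\ref{lem:char}, we have $A\le\int_U\psi(f/\sigma)\,\omega(\nabla f/\eta)\,dx$. Put $T_1=\sqrt N$ and decompose
\[
\psi(z_0/\sigma)=\sigma T_1h(T_1z_0)+\sigma\sum_TTh_T(Tz_0).
\]
Here $T$ runs over the numbers $2^jT_1\le1/\sigma$ with $j\ge0$, and
\[
\hat h(t)=\hat\psi(\sigma T_1t)\,\omega(t),\qquad \hat h_T(t)=\hat\psi(\sigma Tt)\bigl(\omega(t/2)-\omega(t)\bigr).
\]
These functions form a bounded subset of the Schwartz space. Lemma~\ref{lem:block}, with $g=\omega(\cdot/\eta)$ and $\mathfrak m=1$, shows that the sum over $T$ contributes $O(\Theta N^{-1/2}\log\cN)$. For the first term we use Lemma~\ref{lem:char}(2). A regular pair of cells contributes $O(\sigma^2\eta^4)$ to the second moment, and a singular pair contributes $O(\sigma^2T_1\eta^2)$. By \eqref{eq:singular} and \eqref{eq:zone}, this proves \eqref{eq:area}.

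Let $d\zeta$ be the Liouville measure on the unit tangent bundle. By the kinematic formula,
\[
8\eta_0X=\int\#\{t\in[-\eta_0,\eta_0]:\exp(t\zeta)\in\Sigma\}\,d\zeta.
\]
Put $S(x)=2+\sup_{B(x,1)}|\nabla^2f|$. If the integrand is non-zero, then the base point $x$ of $\zeta$ lies in $U$, and Taylor's formula gives $|\nabla f(x)|\le S(x)\eta_0$ and $|f(x)|\le S(x)\eta_0^2$. Hence
\[
\eta_0X\lesssim N^\eps A+\int_{x\in U}\nu_1(\zeta)\,\mathbf 1\{\max(\nu_1(\zeta),S(x))>N^\eps\}\,d\zeta.
\]
By Lemma~\ref{lem:zeros}, \eqref{eq:moments} and the inequalities of H\"older and Markov, the last integral has $L^2$ norm $O(|U|N^{-10})$. Together with \eqref{eq:area}, this gives $\|X\|_2\lesssim\Theta N^{-1/8+4\eps}\log\cN$.
\end{proof}

\subsection{Concluding the proof of Proposition \ref{prop:smooth}}

\begin{proof}
We first dispose of the polar caps on the sphere. Let $\varrho\asymp\ell^{1/4}$ be their radius. Apply Crofton's formula, parametrising the great circles that meet a cap by their point and direction of entry. The nodal length in the cap is then at most $C\varrho$ times the average of $\nu_{2\varrho}(\zeta)$ over the unit vectors based on its boundary. By Lemma~\ref{lem:zeros} its $L^2$ norm is $O(\varrho^2)=O(\ell^{1/2})$.

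It therefore suffices to compare $\int_{\{f=0\}}\chi_U\,ds$ with $\int\chi_UG(Z)\,dx$ in each zone. We call a random variable \emph{negligible} if its $L^2$ norm is $O(\Theta\cN^{-c})$. Put
\begin{equation}\label{eq:pstar}
p_*=p\cdot\bigl(1-\omega(\cdot/\eta_0)\bigr)=\sum_{\eta=2^j\eta_0,\ j\ge0}\eta\,b(\cdot/\eta),\qquad b=p\cdot\bigl(\omega(\cdot/2)-\omega\bigr)\in C_c^\infty(\R^2).
\end{equation}

\emph{Step 1.} By Lemma~\ref{lem:nearsing}, we may insert the factor $1-\omega(\nabla f/\eta_0)$ into $\int_{\{f=0\}}\chi_U\,ds$ with a negligible error. The resulting integral over the level set $\{f=u\}$ is a smooth compactly supported function of $u$. By the coarea formula, its value at $u=0$ is
\begin{equation}\label{eq:LP}
\int\chi_U\,\delta_{T_0}(f)\,p_*(\nabla f)\,dx+\sum_{T=2^jT_0,\ j\ge0}\int\chi_U\,(\delta_{2T}-\delta_T)(f)\,p_*(\nabla f)\,dx.
\end{equation}

\emph{Step 2.} We show that the sum over $T$ is negligible. Put $\eta_T=T^{\eps-1/2}$, and write $p_*=g_T+\tilde g_T$ with $g_T=p_*\,\omega(\cdot/\eta_T)$. The function $\tilde g_T$ vanishes for $|z'|\le\eta_T$ and satisfies $|\partial^\alpha\tilde g_T(z')|\lesssim_\alpha|z'|^{1-|\alpha|}$. Integrating by parts $k$ times along the vector field $\nabla f/|\nabla f|^2$, and using \eqref{eq:moments}, we obtain
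\[
\Bigl\|\int\chi_U\,e^{itf}\,\tilde g_T(\nabla f)\,dx\Bigr\|_2\lesssim_k|U|\,(|t|\eta_T^2)^{-k}.
\]
The Fourier transform of $\delta_{2T}-\delta_T$ is bounded and is supported in $\{T\le|t|\le4T\}$. So $\tilde g_T$ contributes $O(|U|T^{1-2\eps k})$. For large $k$ the sum of these contributions is negligible.

The function $g_T$ vanishes identically unless $2\eta_T>\eta_0$, which forces $T\le N^{4/5}$. By \eqref{eq:pstar}, it is a sum of uniformly smooth bumps of height and width $\eta$, over dyadic $\eta\in[\eta_0,2\eta_T]$. Since $2/5>3/8$, it satisfies \eqref{eq:g} with $\mathfrak m=\eta_T$. By Lemma~\ref{lem:block}, its contribution has $L^2$ norm
\[
\lesssim\Theta\log\cN\,\Bigl(T^{1/2+\eps}N^{-1/2}+T^{2\eps}(T^{-1/2}+N^{-1/4})\Bigr).
\]
The sum of this over dyadic $T\in[T_0,N^{4/5}]$ is $O(\Theta\cN^{-c})$.

\emph{Step 3.} We replace $p_*$ by $p_*^\flat$ in the first term of \eqref{eq:LP}. Let $g=p_*-p_*^\flat$ and $\Phi(z)=\delta_{T_0}(z_0)g(z')$. Then $\hat g$ vanishes for $|t'|<T_0$. By \eqref{eq:pstar} we have $\int|\hat g|\lesssim\sum_\eta\eta(1+\eta T_0)^{-2}\lesssim T_0^{-1}$, and the second condition in \eqref{eq:g} holds as before. On a regular pair of cells, \eqref{eq:inversion} and Lemma~\ref{lem:char}(1) give
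\[
|\E\,\Phi(Z(x))\Phi(Z(y))|\lesssim e^{-cT_0^2}+T_0N^{-10}.
\]
On a singular pair we use $\E\,\Phi(Z(x))^2\lesssim T_0^{-2}\,\E\,\delta_{T_0}(f(x))^2\lesssim T_0^{-1}$. By \eqref{eq:singular} and \eqref{eq:zone}, $\int\chi_U\Phi(Z)\,dx$ is negligible.

\emph{Step 4.} Finally we replace $p_*^\flat$ by $p^\flat$. Since $\int|p-p_*|\lesssim\eta_0^3$, we have $|\delta_{T_0}(z_0)(p-p_*)^\flat(z')|\lesssim T_0^3\eta_0^3$. So the error is deterministically $O(|U|T_0^3N^{-9/8})=O(\Theta N^{-1/20}\log\cN)$.
\end{proof}

\section{Reduction to a quartic polynomial}\label{sec:expand}

Let $\Gamma$ be the tempered distribution $\delta(z_0)|z'|$, and let $\phi$ be the standard Gaussian density on $\R^3$. The expansion of the mean of a Rice distribution gives
\[
(\Gamma*\phi)(z)=\frac12e^{-z_0^2/2}\Bigl(1+\frac{|z'|^2}4-\frac{|z'|^4}{64}+O(|z'|^6)\Bigr)
=\frac12+\frac{|z'|^2-2z_0^2}8+q(z)+O(|z|^6),
\]
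where
\begin{equation}\label{eq:q}
q(z)=\frac{8z_0^4-8z_0^2|z'|^2-|z'|^4}{128}.
\end{equation}
On polynomials, convolution with $\phi$ is inverted by $e^{-\Delta/2}$, which replaces each power of a coordinate by the corresponding monic Hermite polynomial $\mathrm{He}_k$. The quadratic term above is harmonic. We put
\[
Q=e^{-\Delta/2}q,\qquad P=\frac12+\frac{|z'|^2-2z_0^2}8+Q,\qquad H=G-P,
\]
\[
\cQ=\int_MQ(Z)\,dx,\qquad\cR=\int_M\chi\,H(Z)\,dx.
\]
Green's formula gives $\int_M(|\nabla f|^2-2f^2)\,dx=0$. On the sphere, \eqref{eq:moments} gives $\|\int(1-\chi)P(Z)\,dx\|_2\lesssim\ell^{1/2}$. Hence, by Proposition~\ref{prop:smooth},
\begin{equation}\label{eq:main}
\cL=\frac{|M|}2+\cQ+\cR+\cE,\qquad\|\cE\|_2\lesssim\Theta\cN^{-c}.
\end{equation}
This section is devoted to the remainder $\cR$.

\begin{prop}\label{prop:remainder}
On the torus, $\|\cR\|_2\lesssim\Theta\cN^{-1/4}$. On the sphere,
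\[
\|\cR\|_2\lesssim R,\qquad|\E[\cR\cQ]|\lesssim R^2,\qquad|\E\,\cR|\lesssim R^{2/3}.
\]
\end{prop}

\subsection{An Edgeworth expansion}
Let $K(x)$ and $K(x,y)$ be the third moment tensors of $Z(x)$ and of $(Z(x),Z(y))$. Define
\begin{align*}
\rho(x)&=|K(x)|^{1/3}+N(x)^{-1/4},\\
\rho(x,y)&=r(x,y)^{1/2}+|K(x,y)|^{1/3}+N(x)^{-1/4}+N(y)^{-1/4}.
\end{align*}
For points of $\supp\chi$, both quantities lie between $\cN^{-1/4}$ and a constant.

\begin{lem}\label{lem:Edgeworth}
Let $x,y\in\supp\chi$. Then $|\E\,H(Z(x))|\lesssim\rho(x)^6$. If $r(x,y)\le1/2$, then
\[
|\E\,H(Z(x))H(Z(y))|\lesssim\rho(x,y)^{12},\qquad|\E\,H(Z(x))Q(Z(y))|\lesssim\rho(x,y)^{10}.
\]
\end{lem}

\begin{proof}
Write each of the three claims as $|\E\,\Phi(X)|\lesssim\rho^j$, where $X=\sum V_i\xi_i$ and $(\Phi,j)$ is $(H,6)$, $(H\otimes H,12)$ or $(H\otimes Q,10)$. The functions $\Phi$ stay in a bounded set of tempered distributions, and their Fourier transforms are supported in $\{|t|\le4T_0\}$.

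With respect to the Gaussian weight, $\Gamma-P$ is orthogonal to the polynomials of degree at most $5$, and $Q$ is orthogonal to those of degree at most $3$. The pairing of $G-\Gamma$ with a fixed Schwartz function is $O(T_0^{-A})$ for every $A$. A monomial on $\R^3\times\R^3$ of degree less than $12$ has degree at most $5$ in one of the two factors. A monomial of degree less than $10$ has degree at most $5$ in the first factor or at most $3$ in the second. So in all three cases
\begin{equation}\label{eq:orth}
\int\Phi(z)\,z^\alpha e^{-|z|^2/2}\,dz=O(\cN^{-3})=O(\rho^j)\qquad(|\alpha|<j).
\end{equation}

By Lemma~\ref{lem:flat}, $\sum|V_i|^k\lesssim\rho^k$ for each $k\ge4$. In particular $|V_i|\lesssim\rho$. Hence, for $|t|\le c/\rho$, every factor of $\varphi_X(t)$ is close to $1$, and
\[
W(t)=\frac{|t|^2}2+\sum_i\log\E e^{i\langle\xi_i,V_i^{\mathsf T}t\rangle}
\]
is well defined. At $t=0$ the function $W$ and its gradient vanish, its second derivatives are $O(\rho^2)$, and its third derivatives are $O(\rho^3)$. For $k\ge4$, its $k$-th derivatives are $O(\sum|V_i|^k)=O(\rho^k)$ throughout the ball. Therefore $e^{W(\cdot/\rho)}$ has bounded derivatives of each order on the ball of radius $c$.

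Let $\mathcal T$ be the Taylor polynomial of $e^W$ of degree $j-1$ at $0$. Its coefficients are bounded. By Taylor's formula, $|\partial^\alpha(e^W-\mathcal T)(t)|\lesssim_\alpha\rho^j(1+|t|)^j$ for $|t|\le c/\rho$. For these $t$ it follows that
\begin{equation}\label{eq:Edge}
\bigl|\partial^\alpha\bigl(\varphi_X(t)-\mathcal T(t)e^{-|t|^2/2}\bigr)\bigr|\lesssim_\alpha\rho^je^{-c|t|^2}.
\end{equation}
If $c/\rho\le|t|\le10T_0$, then \eqref{eq:Edge} holds for each of the two terms separately, by Lemma~\ref{lem:char}(1) with $N=\cN^{1/5}$ and the bound $1\lesssim(\rho|t|)^j$.

Thus $\rho^{-j}\omega(t/5T_0)(\varphi_X(t)-\mathcal T(t)e^{-|t|^2/2})$ stays in a bounded subset of the Schwartz space. In the Fourier inversion formula for $\E\,\Phi(X)$ we may therefore replace $\varphi_X$ by $\mathcal Te^{-|t|^2/2}$, with an error $O(\rho^j)$. The resulting expression is a combination, with bounded coefficients, of the integrals \eqref{eq:orth}.
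\end{proof}

\subsection{A bound for one cell}

\begin{lem}\label{lem:cell}
For every cell $\mathcal C$ meeting $\supp\chi$, we have $\bigl\|\int_{\mathcal C}(|H(Z)|+|Q(Z)|)\,dx\bigr\|_2\lesssim1$.
\end{lem}

\begin{proof}
The polynomials $P$ and $Q$ are covered by \eqref{eq:moments}. Since $p$ is Lipschitz, $|p^\flat-p|\lesssim1/T_0$, and so $|G(z)|\lesssim1+|\delta_{T_0}(z_0)||z'|$. Write $|\nabla f|$ as a multiple of the average of the absolute directional derivatives, and use the invariance of the Liouville measure. It then suffices to bound in $L^2$ the variable
\[
I=\int_{-1}^1|\delta_{T_0}(F_\zeta(t))|\,|F_\zeta'(t)|\,dt,
\]
uniformly for $\zeta$ based within distance $1$ of $\mathcal C$. Each interval of monotonicity of $F_\zeta$ contributes at most $\int|\delta_{T_0}|=O(1)$ to $I$. By Jensen's formula for $F'_\zeta$,
\[
I\lesssim1+\log\Bigl(\sup_{|z|\le2}|F_\zeta'(z)|\big/|F_\zeta'(0)|\Bigr).
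\]
Lemma~\ref{lem:char}(2) gives $\PP(|F_\zeta'(0)|\le s)\lesssim s$ for $s\ge\cN^{-1/10}$. With \eqref{eq:complex}, this bounds the $L^2$ norm of $I$ on the event $|F_\zeta'(0)|\ge\cN^{-1/10}$. On the complementary event we use $I\lesssim T_0\sup_{[-1,1]}|F_\zeta'|$. By H\"older's inequality and \eqref{eq:moments}, that event contributes $O(T_0\cN^{-1/40})=O(1)$.
\end{proof}

\subsection{Concluding the proof of Proposition \ref{prop:remainder}}

\begin{proof}
We apply Lemma~\ref{lem:Edgeworth} to the regular pairs of cells, and Lemma~\ref{lem:cell} to the singular pairs, on which $\rho(x,y)\gtrsim1$. With all variables ranging over $\supp\chi$, we obtain
\begin{equation}\label{eq:rho}
\begin{gathered}
|\E\,\cR|\lesssim\int\rho(x)^6,\qquad\E\,\cR^2\lesssim\iint\rho(x,y)^{12},\\
\Bigl|\E\Bigl[\cR\int\chi\,Q(Z)\,dx\Bigr]\Bigr|\lesssim\iint\rho(x,y)^{10}.
\end{gathered}
\end{equation}
It remains to estimate the third moments. With $V_i$ the matrix formed by $v_i(x)$ and $v_i(y)$, we have $K(x,y)=\sum_i\E(V_i\xi_i)^{\otimes3}$. By Lemma~\ref{lem:flat} and the Cauchy--Schwarz inequality,
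\begin{equation}\label{eq:Ksup}
|K(x,y)|\lesssim\sum_i|V_i|^3\lesssim N(x)^{-1/2}+N(y)^{-1/2}.
\end{equation}

On the torus, translate $x$ and $y$ simultaneously. As a function of the translation, the term of $K(x,y)$ indexed by $\mu$ has frequencies $\pm\mu,\pm3\mu$ and size $O(\cN^{-3/2})$. By orthogonality the mean of $|K|^2$ is $O(\cN^{-2})$, so by \eqref{eq:Ksup} the mean of $|K|^4$ is $O(\cN^{-3})$. Now Lemma~\ref{lem:r} gives $\iint\rho^{12}\lesssim\Theta^2\cN^{-1/2}$, as required.

On the sphere, rotate $x$, $y$ and their frames simultaneously about the polar axis. The term indexed by $m$ has frequencies $\pm m,\pm3m$, so each frequency arises from boundedly many terms. Denote the mean over these rotations by a bar. By \eqref{eq:envelope}, for all $x,y\in M$,
\begin{equation}\label{eq:Kmean}
\overline{|K(x,y)|^2}\lesssim D(x)^{-3/2}+D(y)^{-3/2},\qquad\overline{|K(x)|^2}\lesssim D(x)^{-3/2}.
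\end{equation}
Writing $|K|^{10/3}=|K|^2|K|^{4/3}$ and using \eqref{eq:Ksup}, we get
\[
\overline{\rho(x,y)^{10}}\lesssim r(x,y)^5+(\log\ell)^{5/2}\bigl(D(x)^{-13/6}+D(y)^{-13/6}\bigr).
\]
On $\supp\chi$ we have $D\gtrsim\ell^{1/4}$, and the integral of $D^{-13/6}$ over this set is $O(\ell^{-1/24})$. By Lemma~\ref{lem:r}, $\iint\rho^{12}\lesssim\iint\rho^{10}\lesssim R^2$. Similarly, $\int\rho(x)^6\lesssim(\log\ell)^{3/2}\int_MD^{-3/2}\lesssim R^{2/3}$. Since $\|\int(1-\chi)Q(Z)\,dx\|_2\lesssim\ell^{1/2}$, the three claims follow from \eqref{eq:rho}.
\end{proof}

We record one more identity for use in both theorems. Since $\sum v_iv_i^{\mathsf T}=I_3$, composition with the linear map $\xi=(\xi_i)\mapsto Z(x)$ commutes with the Laplacian. Therefore
\begin{equation}\label{eq:Wick}
\cQ=e^{-\Delta_\xi/2}\int_Mq(Z(x))\,dx.
\end{equation}
We write $q(\cdot,\cdot,\cdot,\cdot)$ for the symmetric four-linear form associated with $q$.

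\section{Proof of Theorem \ref{thm:sphere}}\label{sec:proofS}

\subsection{Products of spherical harmonics}
In the following lemma, integrals and gradients refer to the unit sphere. The logarithmic growth in part (1) was studied by Sogge and Zelditch \cite{SZ}; we need the constant. Clebsch--Gordan decompositions were applied to the quartic term in the Gaussian case in \cite{MW}.

\begin{lem}\label{lem:products}
The following estimates hold.
\begin{enumerate}
\item $\sum_m\int Y_{\ell,m}^4=\dfrac3{4\pi^2}\,\ell\log\ell+O(\ell)$.
\item $\sum_m\iint|Y_\ell^m(x)|^2|Y_\ell^m(y)|^2\,|x-y|^{-1}\,dx\,dy\lesssim\ell$.
\item For every real spherical harmonic $Y$ of degree $\ell$ with $\int Y^2=1$,
\[
\int q(Y,\nabla Y/R)=-\frac1{96}\int Y^4+O(1).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal H_L$ be the space of complex spherical harmonics of degree $L$, and $\Pi_L$ the orthogonal projection onto it. As a representation of $SO(3)$, $\mathcal H_\ell\otimes\mathcal H_\ell$ is an orthogonal sum of subspaces $E_L\cong\mathcal H_L$, $0\le L\le2\ell$. By Schur's lemma, pointwise multiplication acts on $E_L$ as $\sqrt{\gamma_L}$ times an isometry onto $\mathcal H_L$, for some $\gamma_L\ge0$. Computing its Hilbert--Schmidt norm by the addition theorem gives
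\[
\gamma_L=\frac{(2\ell+1)^2}{8\pi}\int_{-1}^1P_\ell(t)^2P_L(t)\,dt.
\]
This vanishes for odd $L$. For $L=2k$, Adams' formula \cite{Adams} gives
\[
\gamma_{2k}=\frac{(2\ell+1)^2}{4\pi}\,\frac{A_k^2A_{\ell-k}}{(2\ell+2k+1)A_{\ell+k}},\qquad A_k=4^{-k}\binom{2k}k.
\]
By Stirling's formula,
\begin{equation}\label{eq:gamma}
\gamma_{2k}\asymp\frac{\ell^{3/2}}{(k+1)\sqrt{\ell-k+1}}\qquad(0\le k\le\ell),
\end{equation}
and $\gamma_{2k}=\frac\ell{2\pi^2k}(1+O(1/k+k/\ell))$ for $1\le k\le\ell/2$. Hence
\[
\sum_L\gamma_L=\frac{\ell\log\ell}{2\pi^2}+O(\ell),\qquad\sum_L\frac{\gamma_L}{2L+1}\lesssim\ell.
\]

The tensors $Y_\ell^m\otimes\overline{Y_\ell^m}$ form an orthonormal basis of the subspace fixed by rotations about the polar axis. This subspace is the sum of one line from each $E_L$. Consequently
\[
\sum_m\int\bigl|\Pi_L(|Y_\ell^m|^2)\bigr|^2=\gamma_L.
\]
For $m\ne0$ we have $\int Y_{\ell,m}^4=\frac32\int|Y_\ell^m|^4$, and the term $m=0$ is $O(\ell)$. This proves (1). The kernel $|x-y|^{-1}$ acts on $\mathcal H_L$ as multiplication by $4\pi/(2L+1)$, which proves (2).

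For (3), Green's formula gives $\int Y^2|\nabla Y/R|^2=\frac23\int Y^4$. Also $|\nabla Y|^2=(\frac12\Delta+2R^2)Y^2$, so that
\[
|\nabla Y/R|^2=\sum_Ls_L\Pi_L(Y^2),\qquad s_L=2-\frac{L(L+1)}{\ell(\ell+1)}.
\]
Inserting these into \eqref{eq:q}, we get
\[
\int q(Y,\nabla Y/R)=-\frac1{96}\int Y^4+\frac1{128}\sum_L(4-s_L^2)\int|\Pi_L(Y^2)|^2.
\]
Since $Y\otimes Y$ is a unit vector, the last sum is at most $\max_L(4-s_L^2)\gamma_L$. Now $0\le4-s_{2k}^2\lesssim k^2(\ell-k+1)/\ell^3$, so this maximum is bounded by \eqref{eq:gamma}.
\end{proof}

\subsection{The quartic term}
Put $c_{ijkl}=\int_Mq(v_i,v_j,v_k,v_l)\,dx$. By \eqref{eq:Wick}, $\cQ$ is obtained from $\sum c_{ijkl}a_ia_ja_ka_l$ by replacing each power $a_i^s$ with $\mathrm{He}_s(a_i)$. Let $\cQ_0$ be the part of this sum in which the four indices are distinct. It is centred, and its variance does not depend on the law of $a$. It is uncorrelated with $\cQ-\cQ_0$, each term of which involves at most three of the coefficients.

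\begin{lem}\label{lem:quartic}
We have $\Var(\cQ-\cQ_0)\lesssim R^2$ and $\E\,\cQ=R\bigl(-\frac\kappa{32\sqrt2}\log\ell+O(1)\bigr)$.
\end{lem}

\begin{proof}
The means of $\mathrm{He}_1(a),\dots,\mathrm{He}_4(a)$ are $0$, $0$, $\E a^3$ and $\kappa$. So, by Lemma~\ref{lem:products}(1) and (3),
\[
\E\,\cQ=\kappa\sum_ic_{iiii}=\kappa R^2\Bigl(\frac{4\pi}{2\ell+1}\Bigr)^2\Bigl(-\frac1{96}\cdot\frac3{4\pi^2}\,\ell\log\ell+O(\ell)\Bigr).
\]
Since $R=\ell/\sqrt2+O(1)$, this is the second claim.

In $\cQ-\cQ_0$, subtract the mean from each factor $\mathrm{He}_3(a_i)$ and $\mathrm{He}_4(a_i)$. After this, terms with different sets of indices are orthogonal, and each set of indices carries boundedly many terms. What has been subtracted is a constant plus the linear form $4\,\E a^3\sum_k(\sum_{i\ne k}c_{iiik})a_k$. Hence
\begin{equation}\label{eq:diag}
\Var(\cQ-\cQ_0)\lesssim\sum_{i,k,l}c_{iikl}^2+\sum_k\Bigl(\E a^3\sum_ic_{iiik}\Bigr)^2.
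\end{equation}

In the first sum, write the square as a double integral and sum over $k$ and $l$. This gives
\[
\sum_{i,k,l}c_{iikl}^2\lesssim\sum_i\iint_{M^2}r(x,y)^2\,|v_i(x)|^2|v_i(y)|^2\,dx\,dy.
\]
Passing to the unit sphere produces a factor $R^4$. There, by Lemmas~\ref{lem:r} and~\ref{lem:flat},
\[
r^2\lesssim\ell^{-1}\bigl(|x-y|^{-1}+|x+y|^{-1}\bigr),\qquad|v_m|^2\lesssim\ell^{-1}\sum_{|j|\le1}|Y_\ell^{m+j}|^2.
\]
The functions $|Y_\ell^m|^2$ are even and the kernel $|x-y|^{-1}$ is positive definite. So the Cauchy--Schwarz inequality and Lemma~\ref{lem:products}(2) bound the first sum in \eqref{eq:diag} by $CR^4\ell^{-3}\cdot\ell\lesssim R^2$.

For the second sum, note that $K(x)=\E a^3\sum_iv_i(x)^{\otimes3}$. Thus $\E a^3\sum_ic_{iiik}=\int_M\langle B(x),v_k(x)\rangle\,dx$, where $B(x)$ does not depend on $k$ and $|B(x)|\lesssim|K(x)|$. By Green's formula the $v_k$ are orthogonal in $L^2(M;\R^3)$, with squared norm $3\Theta$. By Bessel's inequality and \eqref{eq:Kmean}, the second sum is $O(\Theta\int_MD^{-3/2})=O(\ell^{3/2})$.
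\end{proof}

\subsection{Concluding the proof of Theorem \ref{thm:sphere}}
We use the following case of a theorem of Nourdin, Peccati and Reinert \cite[Theorem 1.2]{NPR}. Consider a sequence of multilinear homogeneous polynomials of a fixed degree at least $2$. Suppose that, for independent standard Gaussian inputs, they have variance $1$ and converge in law to a standard Gaussian. Then the same convergence holds for any independent centred inputs with unit variance and uniformly bounded third absolute moments.

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Recall that $\cV(f_\ell)=\cL/R$, and note that $|M|/2R=2\pi R=\sqrt2\pi\ell+O(1)$. So \eqref{eq:meanS} follows from \eqref{eq:main}, Proposition~\ref{prop:remainder} and Lemma~\ref{lem:quartic}.

Let $\sigma_\ell^2=\Var(\cQ_0)/R^2$. By Proposition~\ref{prop:remainder} and Lemma~\ref{lem:quartic},
\[
|\Cov(\cQ,\cR)|\le|\E[\cQ\cR]|+|\E\,\cQ|\,|\E\,\cR|\lesssim R^2.
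\]
Hence $\Var(\cQ+\cR)=R^2(\sigma_\ell^2+O(1))$, and \eqref{eq:main} gives
\begin{equation}\label{eq:compare}
\Var\cV(f_\ell)=\sigma_\ell^2+O(1+\ell^{-c}\sigma_\ell),\qquad\bigl\|\cV(f_\ell)-\E\,\cV(f_\ell)-\cQ_0/R\bigr\|_2\lesssim1.
\end{equation}
The number $\sigma_\ell$ does not depend on the law of $a$. Applying \eqref{eq:compare} to Gaussian coefficients and comparing with \eqref{eq:Wigman}, we find that $\sigma_\ell^2=\frac1{32}\log\ell+O(1)$. Then \eqref{eq:compare} gives \eqref{eq:varS} for every law.

Similarly, the second estimate in \eqref{eq:compare} and the central limit theorem of \cite{MRW} show that $\cQ_0/(R\sigma_\ell)$ is asymptotically standard normal for Gaussian coefficients. By the theorem quoted above, this remains true when the coefficients are copies of $a$. Since $\sigma_\ell\to\infty$, a last application of \eqref{eq:compare} completes the proof.
\end{proof}

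\section{Proof of Theorem \ref{thm:torus}}\label{sec:proofT}

\subsection{The quartic term}
On the torus $\cQ$ can be computed exactly, as in the Gaussian case \cite{MPRW}.

\begin{lem}\label{lem:quarticT}
Put $b_\mu=|a_\mu|^2$. With all sums taken over $\Lambda_n^+$,
\[
\frac{\cQ}{|M|}=-\frac1{8\cN^2}\sum_{\mu\ne\mu'}(b_\mu-1)(b_{\mu'}-1)\cos2(\theta_\mu-\theta_{\mu'})-\frac1{16\cN^2}\sum_\mu(b_\mu^2-4b_\mu+2).
\]
\end{lem}

\begin{proof}
We have $Z(x)=\cN^{-1/2}\sum_{\mu\in\Lambda_n}a_\mu e^{2\pi i\langle\mu,x\rangle/R}w_\mu$, where $w_\mu=(1,i\sqrt2\,\mu/|\mu|)$. Put $\theta=\theta_\mu-\theta_{\mu'}$. At $(w_\mu,w_{-\mu},w_{\mu'},w_{-\mu'})$, the symmetric forms associated with $z_0^4$, $z_0^2|z'|^2$ and $|z'|^4$ take the values $1$, $\frac23$ and $\frac13(4+8\cos^2\theta)$. Hence
\[
q(w_\mu,w_{-\mu},w_{\mu'},w_{-\mu'})=-\frac{\cos2\theta}{96}.
\]
Four points of a circle centred at the origin sum to zero only if they form two antipodal pairs. There are three ways to pair four positions, and they count the permutations of $(\mu,\mu,-\mu,-\mu)$ twice. Therefore
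\begin{align*}
\frac1{|M|}\int_Mq(Z)\,dx&=-\frac1{32\cN^2}\Bigl(\sum_{\mu,\mu'\in\Lambda_n}b_\mu b_{\mu'}\cos2(\theta_\mu-\theta_{\mu'})-\sum_{\mu\in\Lambda_n}b_\mu^2\Bigr)\\
&=-\frac1{8\cN^2}\sum_{\mu\ne\mu'\in\Lambda_n^+}b_\mu b_{\mu'}\cos2(\theta_\mu-\theta_{\mu'})-\frac1{16\cN^2}\sum_{\mu\in\Lambda_n^+}b_\mu^2.
\end{align*}
Since $b_\mu=|\xi_\mu|^2/2$, the operator $e^{-\Delta_\xi/2}$ maps $b_\mu$ to $b_\mu-1$ and $b_\mu^2$ to $b_\mu^2-4b_\mu+2$. The lemma now follows from \eqref{eq:Wick}.
\end{proof}

\subsection{Concluding the proof of Theorem \ref{thm:torus}}

\begin{proof}
Here $|M|=R^2=2\pi^2n$. By \eqref{eq:main} and Proposition~\ref{prop:remainder},
\begin{equation}\label{eq:finalT}
\Bigl\|\frac{\cV(g_n)}R-\frac12-\frac{\cQ}{|M|}\Bigr\|_2\lesssim\cN^{-1-c}.
\end{equation}
The variables $b_\mu-1$ are centred with variance $\tau$. So the first term in Lemma~\ref{lem:quarticT} is centred. The second has mean $(1-\tau)/(32\cN)$ and variance $O(\cN^{-3})$. This proves \eqref{eq:meanT}.

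By the symmetries of $\Lambda_n$, we have $\sum_{\mu\in\Lambda_n^+}e^{4i\theta_\mu}=\beta_n\cN/2$. The variance of the first term is therefore
\[
\frac{2\tau^2}{64\,\cN^4}\sum_{\mu\ne\mu'}\cos^22(\theta_\mu-\theta_{\mu'})=\frac{\tau^2(1+\beta_n^2)}{256\,\cN^2}+O(\cN^{-3}).
\]
Together with \eqref{eq:finalT}, this proves \eqref{eq:varT}.

Finally, put $W_n=\sqrt{2/\cN}\sum_{\mu\in\Lambda_n^+}(b_\mu-1)e^{2i\theta_\mu}$. The first term in Lemma~\ref{lem:quarticT} equals
\[
\frac1{16\cN}\Bigl(\frac2\cN\sum_{\mu\in\Lambda_n^+}(b_\mu-1)^2-|W_n|^2\Bigr).
\]
By the law of large numbers, the average inside the bracket tends to $\tau$ in probability. If $\beta_n\to\beta$, then by Lindeberg's theorem $W_n$ converges in law to $\sqrt{\tau/2}\,(\sqrt{1+\beta}\,X_1+i\sqrt{1-\beta}\,X_2)$. Since $R=\pi\sqrt{2n}$, \eqref{eq:finalT} now gives \eqref{eq:lawT}.
\end{proof}

\end{document}
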